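\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\setlength\parskip{5pt}
\title[Generic properties of branch point singularities]{Generic properties of branch point singularities: multi-valued minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimal submanifolds of a Riemannian manifold that are given locally by multi-valued $C^{1,\mu}$ graphs, with any number of sheets. We prove that for a generic smooth metric such a submanifold has no branch points, provided its dimension is at least $3$ and its codimension is at least $2$. In codimension $1$ we prove that, for a generic metric, the branching has order $3/2$ along a relatively open dense subset of the branch set. These statements are local. They assume no stability, minimizing property, compactness or boundary condition. They rest on a structure theorem valid for every smooth metric: a relatively open dense subset of the branch set is a smooth submanifold of codimension $2$, along which the order of branching is locally constant.
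\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At a branch point, a minimal submanifold has a tangent plane of higher multiplicity but does not split into smooth sheets. Krummel and Wickramasekera \cite{KW13} began the study of the fine structure of the set of such points with the linear model, two-valued harmonic functions. They proved that the branch set is rectifiable, and that it is a submanifold near points of the lowest possible frequency. In \cite{KW21} they extended this to two-valued $C^{1,\mu}$ minimal graphs.

Two questions remain for minimal graphs. Must the branch set contain a piece of a submanifold when the frequency is not the lowest one? And can branching occur at all when the ambient metric has no special structure? The known examples are complex varieties or are constructed using a symmetry \cite{SW07,Kru,FMM}. We answer the first question, and the second in codimension at least $2$, for any number of sheets.

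Throughout, $(\mathcal M,g)$ is a smooth Riemannian manifold of dimension $n+m$ with $n\ge3$ and $m\geq 1$. We write $(X,t)\in\R^n\times\R^m$ for arbitrary smooth local coordinates, and $\mathcal A_Q(\R^m)$ for Almgren's space of unordered $Q$-tuples.

\begin{definition}\label{def}
Let $\Omega\subset\R^n$ be open and $\mu\in(0,1)$. A continuous map $u:\Omega\to\mathcal A_Q(\R^m)$ is a \emph{branched minimal graph} if:
\begin{itemize}
\item[(i)] near each point outside a relatively closed set of $\mathcal H^{n-1}$-measure zero, the values of $u$ are given by $Q$ smooth functions $u_i$ whose graphs are minimal with respect to $g$;
\item[(ii)] the unordered tuple of the jets $(u_i,Du_i)$ extends to a locally $\mu$-H\"older map on $\Omega$.
\end{itemize}
The \emph{branch set} $\B_u$ consists of the points near which there are no such functions $u_i$.
\end{definition}

For stationary $C^{1,\mu}$ graphs in Euclidean space, (i) follows from the dimension bounds of \cite{SW16} for $Q=2$ and of \cite{Luc} for general $Q$; see also \cite{KMW,Sta}. For area minimizing currents it follows from \cite{Alm}.

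Call $Z\in\B_u$ \emph{regular} if the following hold in a neighborhood of $Z$. The set $\B_u$ is a $C^\infty$ submanifold of dimension $n-2$. The function $u$ is a sum, with integer multiplicities, of smooth functions and of multi-valued parts whose sheets are permuted cyclically around $\B_u$. For each such part, with $q\geq2$ sheets say, there are $\gamma>0$ and a non-integer $\alpha\in q^{-1}\Z$, $\alpha>1$, such that near every $Y\in\B_u$ its values are
\[
 \bar u(X)+\re\big(c_Y z_Y(X)^{\alpha}\big)+O(|X-Y|^{\alpha+\gamma}),\qquad c_Y\in\C^m\setminus\{0\}.
\]
Here $\bar u$ is the average of the part, and $z_Y$ is a complex coordinate on the normal plane of $\B_u$ at $Y$, conformal for the induced metric. We call $\alpha$ the \emph{order} of the part.

\noindent{\bf Theorem A.} \emph{For every smooth metric $g$ and every branched minimal graph $u$, the regular points form a relatively open dense subset of $\B_u$.}

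Our main result is the following.

\noindent{\bf Theorem B.} \emph{Let $n\ge3$ and $m\ge2$. There is a residual set of metrics on $\mathcal M$, in the $C^\infty$ topology, for which every $n$-dimensional branched minimal graph has empty branch set. Thus, for these metrics, every such graph is locally a union of smooth minimal submanifolds.}

\noindent{\bf Theorem C.} \emph{Let $n\ge3$ and $m=1$. There is a residual set of metrics on $\mathcal M$, in the $C^\infty$ topology, for which every branched minimal graph has order $3/2$ at all of its regular branch points.}

The residual sets do not depend on $Q$, $\mu$ or the coordinates.

For surfaces, the generic absence of branch points is a global theorem, proved with Fredholm theory on spaces of parametrized surfaces. See B\"ohme and Tromba \cite{BT}, Moore \cite{Moo}, and, for area minimizing currents, White \cite{Whi}. No such space is available in higher dimensions, where the branch set is itself unknown and may be singular \cite{FMM}. In other respects the generic theory is worse in higher dimensions: Liu \cite{Liu} has shown that area minimizers are not generically smooth. Theorem~B shows that $C^{1,\mu}$ branch points are not among the persistent singularities.

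The closest earlier results to Theorem~A concern the lowest frequency: \cite[Theorem C]{KW13}, its nonlinear analytic version in \cite{KW21}, and the theorem of Li, Parise and Zhang \cite{LPZ} on $\Z_2$-harmonic spinors. For recent structure theorems on branch points of area minimizing currents, see \cite{KW26}.

\noindent{\bf Remark.} Two things are not proved here. We do not estimate the size of the non-regular set in Theorems~A and~C. Also, an area minimizing current need not be a $C^{1,\mu}$ graph near a flat singular point, and Theorem~B says nothing about points where it is not.

\noindent{\bf Outline of the proof.} Sections 2--4 find a piece of the branch set on which the frequency is almost constant and the monodromy is visible at every scale. The monodromy prevents gaps in the branch set. A blow-up argument in the manner of \cite{Sim93,KW13} then gives decay to cylindrical functions $\re(cz^\alpha)$.

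Near such a piece, a solution of the linearized equation may contain terms $z^l$ with $l<\alpha$, and all of them must vanish. Moving the branch set compensates only for multiples of $cz^{\alpha-1}$. The problem is therefore overdetermined unless $\alpha=3/2$ and $m=1$, the scalar case whose deformation theory was developed by Donaldson \cite{Don}.

Generic non-existence for an overdetermined problem is familiar when the obstruction involves a finite jet of the metric, as in \cite{MW}. Our obstruction is nonlocal. We add to the metric a small plane wave of high frequency. In Section~5 we bound the derivatives of the solution along the branch set uniformly in the frequency, combining tangential difference quotients, as in \cite{Kru}, with Simon's scaling method \cite{Sim97}. A high derivative, blown up at the wavelength, then solves a constant coefficient problem. Section~6 shows that this problem has no solution.

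\section{Preliminaries: branched minimal graphs}

\noindent{\bf Sheets.} The graph of a smooth function $f$ is minimal if and only if $f$ solves either of the systems
\begin{equation}\label{mss}
 D_j\big(A^j(X,f,Df)\big)=B(X,f,Df),\qquad G^{jk}(X,f,Df)D_{jk}f=b(X,f,Df).
\end{equation}
The first is the Euler--Lagrange system of the area. In the second, $(G^{jk})$ is the inverse of the induced metric. The difference of two solutions satisfies a linear system with scalar principal part, and so has the unique continuation property. Hence the distinct germs of the functions $u_i$ form a covering space of $\Omega\setminus\B_u$, of degree at most $Q$.

We recall that a closed $\mathcal H^{n-1}$-null set does not disconnect a ball, and that it is removable for an equation $\dv F=f$ with $F$ and $f$ bounded.

Call a $q$-valued branched minimal graph \emph{irreducible} if $q\ge2$ and the covering is connected and of degree $q$ over $B\setminus\B_u$, for every ball $B$ meeting $\B_u$.

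\begin{lemma}\label{reduce}
Every ball meeting $\B_u$ contains a ball $B$ meeting $\B_u$ in which $u$ is a sum, with multiplicities, of smooth functions and of at least one irreducible graph. Each irreducible summand has branch set $\B_u\cap B$, and all its sheets have the same $1$-jet at each point of that set.
\end{lemma}

\begin{proof}
Among the smaller balls meeting $\B_u$, choose $B$ to maximize the number of components of the covering over $B\setminus\B_u$. Each component then stays connected over every smaller ball meeting $\B_u$.

Let $Y\in\B_u\cap B$. The jets of one component over $B_\rho(Y)\setminus\B_u$ form a connected set lying within $C\rho^\mu$ of $Q$ points. This set therefore has diameter at most $C\rho^\mu$. The same reasoning applies to a single sheet over a ball disjoint from $\B_u$. So the jets of each component are H\"older continuous, and they coincide on $\B_u$. A component of degree $1$ is a $C^{1,\mu}$ weak solution of \eqref{mss}, hence smooth. As $B$ meets $\B_u$, some component has larger degree.
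\end{proof}

From here to the end of Section~4, $u$ is irreducible and $q$-valued. We work in a small ball, with constants depending on $u$. Write $\B=\B_u$ and $d=\dist(\cdot,\B)$. Let $\bar u\in C^{1,\mu}$ be the average of $u$, let $v$ have the sheets $v_i=u_i-\bar u$, and put
\[
 |v|^2=\sum_i|v_i|^2,\qquad \|v\|_{Y,\rho}=\sup_{B_\rho(Y)}|v|,\qquad v^*(X)=\|v\|_{X,d(X)/2}.
\]
Other quadratic expressions in $v$ are summed over the sheets in the same way. For $Y\in\B$, let $G_Y$ be the common induced metric of the sheets at $Y$, regarded as a constant metric on $\R^n$, and let $\Delta_Y$ be its Laplacian. We may assume that $G_Y$ is very close to the Euclidean metric.

Interior Schauder estimates on $B_{d(X)}(X)$ give $|D^ku_i|\le C_kd^{1+\mu-k}$ for $k\ge2$. Subtracting the second equation in \eqref{mss} for two sheets, we find that $w=u_i-u_l$ satisfies
\[
 G^{jk}(X,u_i,Du_i)D_{jk}w=O(d^{\mu-1})(|w|+|Dw|),
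\]
with the corresponding scale invariant bounds on derivatives of the coefficients. Consequently, for $Y\in\B$,
\begin{gather}
 |v|\le Cd^{1+\mu},\qquad d^k|D^kv|\le C_kv^*,\label{interior}\\
 |\Delta_Yv|+d\,|D\Delta_Yv|\le C|X-Y|^\mu d^{-2}v^*.\label{frozen}
\end{gather}

\noindent{\bf Harmonic functions on cyclic covers.} Write $X=(x,y)\in\R^2\times\R^{n-2}$ and $z=x_1+ix_2=re^{i\theta}$. The \emph{axis} is the set $\{r=0\}$. On the $k$-fold cover of its complement, $\theta\in\R/2\pi k\Z$. If $\varphi=\re(cz^\alpha)$ and $\eta\in\C=\R^2$, the derivative of $\varphi$ in the direction $\eta$ is $D\varphi\cdot\eta=\re(\alpha c\eta z^{\alpha-1})$.

\begin{lemma}\label{modes}
Let $\alpha\in k^{-1}\Z$, $\alpha>1$ and $\varphi=\re(cz^\alpha)$ with $|c|=1$. Let $W$ be bounded and harmonic on the $k$-fold cover of $B_1\setminus\{r=0\}$. Suppose that for each $y$ there is $\eta(y)\in\C$ with
\[
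 W(x,y)=D\varphi\cdot\eta(y)+O(r^\alpha|\log r|)\qquad\text{as }r\to0.
\]
Then $\eta$ is smooth, and for some constant vector $c'$ we have on $B_{1/2}$
\[
 \big|W-D\varphi\cdot(\eta(0)+D\eta(0)y)-\re(c'z^\alpha)\big|\le C|X|^{\alpha+1/k}\sup|W|.
\]
\end{lemma}

\begin{proof}
Separation of variables writes $W$ as a sum of homogeneous harmonic functions $\re(z^lP(r^2,y))$, with $0\le l\in k^{-1}\Z$ and $P$ a polynomial. Boundedness excludes negative powers and logarithms. The terms of degree at least $\lambda$ add up to $O(|X|^\lambda\sup|W|)$ on $B_{1/2}$, and harmonicity determines each $P$ from $P(0,y)$.

By hypothesis, the coefficient of $z^l$ on the axis is $\alpha c\eta(y)$ for $l=\alpha-1$, and is zero for all other $l<\alpha$. The only remaining terms of degree less than $\alpha+1/k$ are those displayed.
\end{proof}

\section{Monotonicity of frequency and a first blow-up}

Fix $\beta\in(1,1+\mu]$ with $\beta<1+1/q!$. A \emph{harmonic pair} $(\varphi,A)$ in a ball, or in $\R^n$, consists of a closed set $A$ and a $q$-valued function $\varphi$ with two properties. Near each point outside $A$, $\varphi$ is given by $q$ harmonic functions. Locally, $|\varphi|\le C\dist(\cdot,A)^\beta$.

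\begin{lemma}\label{pairs}
Let $(\varphi,A)$ be a harmonic pair with $\varphi\not\equiv0$.
\begin{itemize}
\item[(a)] Almgren's frequency function of $\varphi$ about any point is nondecreasing, and it is constant only if $\varphi$ is homogeneous about that point.
\item[(b)] Suppose that the pair is defined in $\R^n$, that $0\in A$, and that $\varphi$ is homogeneous of degree $\alpha$ about every point of $A$. Then $P=\operatorname{span}A$ has dimension at most $n-2$, and $q!\,\alpha\in\Z$. If $P$ is the axis, the sheets of $\varphi$ have the form $\re(c_iz^\alpha)$.
\item[(c)] $\dim_{\mathcal H}A\le n-2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We follow \cite[Section 2]{SW16}. Since $|D\varphi|\le C\dist(\cdot,A)^{\beta-1}$, the function $|D\varphi|^2$ is continuous and vanishes on $A$. Outside $A$ we have $\Delta|D\varphi|^2=2|D^2\varphi|^2$. Applying this to convex truncations of $|D\varphi|^2$ shows that $|D^2\varphi|$ is locally square integrable up to $A$. The identities
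\[
 \dv(\varphi\cdot D\varphi)=|D\varphi|^2,\qquad D_j\big(\tfrac12|D\varphi|^2\delta_{jk}-D_j\varphi\cdot D_k\varphi\big)=0
\]
therefore extend across $A$, by a cutoff of the form $\zeta(|D\varphi|/\varepsilon)$. They imply (a) as in \cite{Alm} or \cite[Section 3]{KW13}.

(b) Subtracting Euler's identities at $0$ and at $Y\in A$ gives $Y\cdot D\varphi=0$. So $\varphi$ is invariant along $P$. As $\alpha\geq\beta>1$, this rules out $\dim P\ge n-1$. If $\dim P\le n-3$, the complement of $P$ is simply connected, and the sheets are harmonic polynomials. If $\dim P=n-2$, they are $\re(c_iz^\alpha)$, and multiplication by $e^{2\pi i\alpha}$ permutes the $c_i$.

(c) The frequency is at least $\beta$ at every point of $A$. By (a), blow-ups of harmonic pairs are therefore harmonic pairs. Federer's dimension reduction applies, because no nonzero homogeneous pair depends on only one variable.
\end{proof}

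\begin{lemma}\label{apriori}
For all small $\rho$ and all $Y$,
\begin{gather}
 |v|\le C(d/\rho)^\beta\|v\|_{Y,2\rho}\quad\text{on }B_{3\rho/2}(Y),\label{decay}\\
 \sup_{B_\rho(Y)}\big(|v|^2+\rho^2|Dv|^2\big)\le C\rho^{-n}\int_{B_{2\rho}(Y)}|v|^2.\label{sup}
\end{gather}
If $Y\in\B$, then also
\begin{equation}\label{hardy}
 \int_{B_\rho(Y)}d^{-3}(v^*)^2\le C\rho^{n-3}\|v\|_{Y,4\rho}^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be the supremum over $B_{2\rho}(Y)\setminus\B$ of $|v(X)|\,\big((2\rho-|X-Y|)/d(X)\big)^\beta$. It is finite by \eqref{interior}. Suppose that $K/\|v\|_{Y,2\rho}\to\infty$ along a sequence with $\rho\to0$. Choose $X$ where the supremum is attained up to a factor $2$. Then $d(X)/(2\rho-|X-Y|)\to0$.

Rescale by $d(X)$ about a nearest point of $\B$, and divide by $|v(X)|$. By \eqref{interior} and \eqref{frozen}, after a linear change of variables we obtain in the limit a nonzero harmonic pair in $\R^n$ with $|\varphi|\le C\dist(\cdot,A)^\beta$ everywhere. By Lemma~\ref{pairs}(a), $\varphi$ is homogeneous of degree $\beta$ about every point of $A$. This contradicts Lemma~\ref{pairs}(b) and proves \eqref{decay}.

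From \eqref{decay} and interior estimates, $\rho\sup_{B_\rho(Y)}|Dv|\le C\|v\|_{Y,2\rho}$ for every small ball. Interpolation and the usual absorption lemma \cite[Section 2.8]{Sim96} give \eqref{sup}.

It follows also that any locally bounded sequence of normalized rescalings of $v$, with radii tending to zero, has a subsequence converging to a harmonic pair. Here $A$ is the limit of the rescaled branch sets. The convergence is locally uniform, and it is smooth, sheet by sheet, outside $A$.

To prove \eqref{hardy}, put $\Pi(Y,\rho)=\rho^{n-3}\|v\|_{Y,4\rho}^2$. We claim that there is $\sigma>0$ such that, for small $\rho$, the set $\B\cap\overline B_{2\rho}(Y)$ is covered by balls $B_{\rho_i/2}(Y_i)$ with
\[
 Y_i\in\B\cap B_{3\rho}(Y),\qquad\sigma\rho\le\rho_i\le\rho/8,\qquad\sum_i\Pi(Y_i,\rho_i)\le\tfrac12\Pi(Y,\rho).
\]
Otherwise, rescale a sequence of counterexamples, with $\sigma,\rho\to0$, and divide by $\|v\|_{Y,4\rho}$. We obtain a harmonic pair in $B_4$. Either $\varphi\equiv0$, or $\dim_{\mathcal H}A\le n-2<n-3+2\beta$. In both cases $A\cap\overline B_2$ has a finite cover for which the corresponding sum is less than $1/4$. A small perturbation of this cover works for late terms of the sequence, which proves the claim.

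On $B_\rho(Y)\setminus\bigcup_iB_{\rho_i}(Y_i)$ we have $d\ge\sigma\rho/2$. This set therefore contributes at most $C\,\Pi(Y,\rho)$ to the integral. Iterating the claim gives \eqref{hardy}.
\end{proof}

Fix $Y\in\B$, and use linear coordinates centered at $Y$ in which $G_Y$ is Euclidean. Let $I=I_Y(\rho)$, $\mathsf D$ and $\mathsf E$ be the mean values over $B_\rho$ of
\[
 |v|^2,\qquad\tfrac12(\rho^2-|X|^2)|Dv|^2,\qquad|X\cdot Dv|^2,
\]
respectively. Put $N_Y(\rho)=\mathsf D/I$.

\begin{lemma}\label{frequency}
For each $\Lambda$ there are $\rho(\Lambda)>0$ and $C$ with the following property. Suppose that
\begin{equation}\label{finite}
 I_Y(256\rho_0)<\Lambda I_Y(\rho_0)\qquad\text{for some }\rho_0\le\rho(\Lambda).
\end{equation}
Then $N_Y(\rho)+C\rho^\mu$ is nondecreasing on $(0,\rho_0]$, and $|\rho I_Y'/2I_Y-N_Y|\le C\rho^\mu$ there. The set of $Y\in\B$ satisfying \eqref{finite} for some $\Lambda$ is relatively open and dense in $\B$.
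\end{lemma}

\begin{proof}
Multiply $\Delta_Yv$ by $(\rho^2-|X|^2)v$ and by $(\rho^2-|X|^2)X\cdot Dv$, and integrate by parts. By \eqref{hardy}, a cutoff at distance $\varepsilon$ from $\B$ leaves no term as $\varepsilon\to0$. Using \eqref{frozen}, \eqref{hardy} and \eqref{sup}, we get
\[
 \tfrac12\rho I'=\mathsf D+e_1,\qquad\rho\mathsf D'=2\mathsf E+e_2,\qquad|e_1|+|e_2|\le C\rho^\mu I(16\rho).
\]
Also $\mathsf D\le CI(16\rho)$, and $(\rho I'/2)^2\le I\mathsf E$ by the Cauchy--Schwarz inequality. Hence
\[
 \rho N_Y'\ge\frac{2(\mathsf D+e_1)e_1}{I^2}+\frac{e_2}{I}.
\]
So the two conclusions hold on any interval on which $I(16\rho)/I(\rho)$ is bounded, with $C$ depending on the bound.

By \eqref{finite}, this ratio is at most $\Lambda'=16^{2n}\Lambda$ on $[\rho_0,16\rho_0]$. Suppose that it is at most $2\Lambda'$ on $[\rho_1,16\rho_0]$. The two conclusions then show that it is at most $\Lambda'e^{C\rho_0^\mu}<2\Lambda'$ on $[\rho_1,\rho_0]$. By continuity we may take $\rho_1=0$.

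Openness is clear. Suppose that \eqref{finite} fails at all points of $\B$ in some ball. Taking $\Lambda=256^8$ and using \eqref{sup}, we get $|v|\le Cd^4$ locally. Average the first system in \eqref{mss} over the sheets. The result holds weakly across $\B$, and it differs from the equation for $\bar u$ by terms that are quadratic in $(v,Dv)$ and of class $C^2$. Thus $\bar u\in C^{2,1/2}$, and the $D^2u_i$ are bounded. Hence
\[
 |G^{jk}(X,\bar u,D\bar u)D_{jk}v|\le C(|v|+|Dv|),
\]
with Lipschitz scalar coefficients.

For solutions of such an inequality, the frequency argument of Garofalo and Lin \cite{GL} bounds $I_Y(256\rho)/I_Y(\rho)$ as $\rho\to0$, unless the solution vanishes near $Y$. That argument uses only the divergence theorem for vector fields quadratic in $(v,Dv)$. In our situation these fields are single-valued and Lipschitz, so it applies, just as in \cite[Section 8]{SW16}. Since $Y$ is a branch point, $v$ does not vanish near $Y$. Thus \eqref{finite} holds, a contradiction.
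\end{proof}

\begin{corollary}\label{pinched}
There is a dense set of points $Z\in\B$ with the following property, for some $\alpha=\alpha(Z)>1$. If $Y_j\in\B$, $Y_j\to Z$ and $\rho_j\to0$, then a subsequence of $v(Y_j+\rho_j\,\cdot\,)/I_{Y_j}(\rho_j)^{1/2}$ converges to a nonzero pair as in Lemma~\ref{pairs}{\rm(b)}, harmonic with respect to $G_Z$.
\end{corollary}

\begin{proof}
On the open dense set of Lemma~\ref{frequency}, the function $Y\mapsto N_Y(0^+)$ is upper semicontinuous. By Baire's theorem its points of continuity are dense. If $Z$ is one of them, then $N_Y(\rho)\to\alpha=N_Z(0^+)$ as $Y\to Z$ in $\B$ and $\rho\to0$. So the limit has constant frequency $\alpha$ about every point of $A$.
\end{proof}

\section{Asymptotic decay along a piece of the branch set}

Fix $Z$ and $\alpha$ as in Corollary~\ref{pinched}. Write $P^s$ for the $s$-neighborhood of a plane $P$. Given $\delta>0$, for all $Y\in\B$ near $Z$ and all small $\rho$ there is an $(n-2)$-plane $P\ni Y$ with
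\[
 \B\cap B_{\rho/\delta}(Y)\subset P^{\delta\rho}.
\]
Call $(Y,\rho)$ \emph{linked} if, for some such $P$, the sheets have nontrivial monodromy over $B_{\rho/\delta}(Y)\setminus P^{2\delta\rho}$.

\begin{lemma}\label{linked}
If $\delta$ is small, there are linked pairs $(Y,\rho)$ arbitrarily close to $(Z,0)$. For such a pair, every point of $P\cap B_{10\rho}(Y)$ is within $\delta\rho$ of $\B$. Moreover, $(Y',\rho')$ is linked for all $Y'\in\B\cap B_\rho(Y)$ and $\rho'\le\rho$.
\end{lemma}

\begin{proof}
Suppose that no pair near $(Z,0)$ is linked. Then for $Y\in\B$ near $Z$ and small $s$, every loop in $B_{s/2\delta}(Y)\cap\{d\ge s/4\}$ has trivial monodromy, because it can be pushed off $P^{2\delta s}$ without meeting $\B$.

By irreducibility, any small ball $B_\sigma(Z)$ contains a loop with nontrivial monodromy. It lies in $\{d\ge s\}$ for some $s\in(0,\sigma)$. We replace it by such a loop in $\{d\ge2s\}$, as follows. Cut it into arcs of diameter at most $s$. Move each endpoint with $d\le4s$ straight away from the local plane $P$ until $d\ge4s$. Along the way $d\ge s/2$. For each arc with a moved endpoint, join the two new endpoints within $\{d\ge2s\}$ by a path of diameter at most $Cs$, going around the local plane. The new and the old path together form a loop with trivial monodromy. The other arcs already lie in $\{d\ge2s\}$.

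The new loop lies within $Cs$ of the old one and has conjugate monodromy. Repeat the construction until $s\ge\sigma$. We obtain a loop in $B_{Cs}(Z)\cap\{d\ge s\}$ with nontrivial monodromy, which is a contradiction.

Now let $(Y,\rho)$ be linked. Every disc of radius $\rho$ normal to $P$ and centered in $P\cap B_{10\rho}(Y)$ meets $\B$, since its boundary has nontrivial monodromy. This proves the second assertion. It also shows that, for $\rho'\in[\rho/2,\rho]$, the plane associated with $(Y',\rho')$ is close to $P$. The same circles then show that $(Y',\rho')$ is linked. Iteration gives the last assertion.
\end{proof}

Consider linked pairs only. Off a thin tube around $P$, we regard $v$ as the $\R^{qm}$-valued function $(v_1,\dots,v_q)$ on the $q!$-fold cover. A \emph{$Y$-cylinder} with axis $P\ni Y$ is a function $\varphi=\re(cz^\alpha)$, where $0\ne c\in\C^{qm}$ and $z$ is an isometric complex coordinate on the $G_Y$-normal plane of $P$. Define
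\[
 \epsilon(Y,\rho)=\inf_\varphi\ \frac{1}{|c|\rho^\alpha}\sup_{B_\rho(Y)\setminus P^{\rho/30}}|v-\varphi|,
\]
where the infimum is over $Y$-cylinders with $\B\cap B_{2\rho}(Y)\subset P^{\rho/100}$. Let $\omega(Y,\rho)$ be the supremum of $\epsilon(Y',\rho')$ over all $Y'\in\B$ and $\rho'$ with $B_{2\rho'}(Y')\subset B_{2\rho}(Y)$.

Along linked pairs, the limit set $A$ in Corollary~\ref{pinched} is a full $(n-2)$-plane. By Lemmas~\ref{pairs}(b) and~\ref{linked}, there are therefore balls, centered on $\B$ arbitrarily near $Z$, in which all small pairs are linked and $\omega$ is as small as we wish. We work in such a ball.

Cylinders depend smoothly on their coefficient, their axis and the metric. The derivative with respect to the coefficient and the axis is injective, even after restriction to a ball off the axis. Hence two normalized cylinders that are $\varepsilon$-close on such a ball have coefficients and axes within $C(\varepsilon+|G_Y-G_{Y'}|)$ of each other, for suitable phases of $z$.

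\begin{lemma}\label{improve}
There is $C$ with the following property. For each $\vartheta\in(0,1/16)$, if $\omega(Y,\rho)+\rho^{\mu/2}$ is sufficiently small, then
\[
 \epsilon(Y,\vartheta\rho)\le C\vartheta^{1/q!}\big(\omega(Y,\rho)+\rho^{\mu/2}\big).
\]
\end{lemma}

\begin{proof}
Take a sequence with $\omega_j=\omega(Y_j,\rho_j)+\rho_j^{\mu/2}\to0$. Rescale so that $Y_j=0$, $\rho_j=1$ and $G_{Y_j}$ is Euclidean. Normalize so that a nearly optimal cylinder $\varphi_j$ has axis $\{r=0\}$ and $|c_j|=1$. We may assume that $\varphi_j\to\varphi$.

Let $Y'$ be a branch point in $B_{1/2}$. Compare $\varphi_j$ successively with nearly optimal cylinders for the pairs $(Y',2^{-i})$, $i\ge2$. The first comparison shows that $Y'$ is within $C\omega_j$ of the axis. The subsequent ones show that, for each fixed $i$ and all large $j$,
\begin{equation}\label{chain}
 |v_j-\varphi_j(\cdot-Y')|\le Ci\,2^{-i\alpha}\omega_j\qquad\text{on }B_{2^{-i}}(Y')\cap\{r\ge2^{-i}/20\}.
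\end{equation}

By Lemma~\ref{linked}, for every $|y|<1/4$ there is such a point $Y'$ in the normal disc through $(0,y)$. For $y=0$ we take $Y'=0$. So the functions $(v_j-\varphi_j)/\omega_j$ are locally bounded off the axis in $B_{1/4}$. By \eqref{frozen}, their Laplacians tend to zero. Let $W$ be a subsequential limit. Dividing \eqref{chain} by $\omega_j$ gives
\[
 |W(x,y)-D\varphi\cdot\eta(y)|\le Cr^\alpha|\log r|,\qquad|\eta|\le C,\qquad\eta(0)=0.
\]
Lemma~\ref{modes} now gives
\[
 W=D\varphi\cdot D\eta(0)y+\re(c'z^\alpha)+O(|X|^{\alpha+1/q!}).
\]
The first two terms are the first order change of $\varphi$ under a tilt of the axis and a change of the coefficient. Making these changes in $\varphi_j$, with size $\omega_j$, proves the estimate for large $j$.
\end{proof}

\begin{theorem}\label{piece}
Let $u$ be irreducible and $0<\gamma<\min\{\mu/2,1/q!\}$. Every ball meeting $\B$ contains a ball meeting $\B$ in which $\B$ is an $(n-2)$-dimensional $C^{1,\gamma}$ submanifold and the sheets are permuted cyclically around $\B$.

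In this ball there is a non-integer $\alpha\in q^{-1}\Z$, $\alpha>1$, with the following property. For each $Y\in\B$ there is $\varphi_Y=\re(c_Yz_Y^\alpha)$, with axis tangent to $\B$ at $Y$ and $c_Y\in\C^m$, $C^{-1}\le|c_Y|\le C$, such that on the $q$-fold cover
\begin{equation}\label{asymp}
 |D^k(v-\varphi_Y)(X)|\le C|X-Y|^{\alpha+\gamma-k}\qquad\text{for }k\le2\text{ and }d(X)\ge|X-Y|/10.
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{improve} at the pairs $(Y',\rho'/\vartheta)$. This gives
\[
 \omega(Y,\vartheta\rho/2)\le C\vartheta^{1/q!}\big(\omega(Y,\rho)+\rho^{\mu/2}\big).
\]
Fixing $\vartheta$ small and iterating, we get $\omega(Y,\rho)\le C\rho^\gamma$.

The nearly optimal cylinders at $Y$ therefore converge at the rate $\rho^\gamma$ to a cylinder $\varphi_Y$, which depends $\gamma$-H\"older continuously on $Y$. The set $\B\cap B_\rho(Y)$ lies within $C\rho^{1+\gamma}$ of the axis of $\varphi_Y$, and it has no gaps by Lemma~\ref{linked}. So $\B$ is a $C^{1,\gamma}$ submanifold. Estimate \eqref{asymp} follows from \eqref{frozen} and interior estimates.

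By irreducibility the monodromy is a $q$-cycle. Thus $v$ is one $\R^m$-valued function on the $q$-fold cover, and $q\alpha\in\Z$. Its average over the sheets is zero, so $\alpha\notin\Z$.
\end{proof}

Applying \eqref{asymp} also at a point of $\B$ nearest to $X$, we see that the case $k=0$ holds without the restriction on $d(X)$.

\begin{lemma}\label{chart}
In the situation of Theorem~\ref{piece}, let $(X',t')$ be other coordinates whose fibers $\{X'=\mathrm{const}\}$ are transverse to the tangent plane over a point $Y\in\B$. Near that point the same submanifold is an irreducible $q$-valued graph in the new coordinates, and $\|v'\|_{Y',\rho}$ is comparable to $\rho^\alpha$ at all its branch points $Y'$.
\end{lemma}

\begin{proof}
The map $\Theta(X)=X'(X,\bar u(X))$ is a $C^{1,\mu}$ diffeomorphism near $Y$. On the $q$-fold cover, $\Theta^{-1}(X'(X,u(X)))=X+e(X)$, where $e=O(d^\alpha)$ and $De\to0$ as $d\to0$. Since $\B$ is $C^1$, the maps $X+se(X)$, $0\le s\le1$, are proper local diffeomorphisms over the complement of $\B$ near $Y$. So all of them are connected coverings of degree $q$. This gives the graph representation, with branch set $\Theta(\B)$. The tangent planes are still H\"older continuous, and distances between sheets change by bounded factors.
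\end{proof}

\section{A priori estimates: derivatives along the branch set}

Fix $q\geq2$, a non-integer $\alpha\in q^{-1}\Z$ with $\alpha>1$, and $\gamma\in(0,1/q!)$. In particular $\gamma<\alpha-1$. Let $\varphi=\re(cz^\alpha)$ with $c\in\C^m$ and $|c|=1$. In the rest of the paper, $C_0$ denotes constants depending only on $n,m,q,\alpha,\gamma$.

\noindent{\bf Function spaces.} Let $D_R=\{r+|y|<R\}$. Unless stated otherwise, functions live on the $q$-fold cover of $D_R\setminus\{r=0\}$, and $C^\gamma$ refers to the length metric there. Let $\mathcal W=\{1/2<r<2,\ |y|<2\}$.

For $\tau>0$, we say that $F\in\mathcal C^\tau(D_R)$ if for each $Y\in D_R$ on the axis there is a function $F_Y$, independent of $y$ and homogeneous of degree $\tau$, such that the norm
\[
 \sup_Y\|F_Y\|_{C^\gamma(\mathcal W)}+[F],\qquad[F]=\sup_{Y,\ \rho\le R}\rho^{-\tau-\gamma}\big\|(F-F_Y)(Y+\rho\,\cdot\,)\big\|_{C^\gamma(\mathcal W)},
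\]
is finite. The last norm is taken over the part of $\mathcal W$ that is mapped into $D_R$. Comparing $F_Y$ and $F_{Y'}$ at the scale $|Y-Y'|$ gives
\begin{equation}\label{pointwise}
 |F-F_0|\le C_0[F]\,r^\tau|X|^\gamma.
\end{equation}
Multiplication by $C^\gamma$ functions preserves $\mathcal C^\tau$, and $\mathcal C^\alpha\subset\mathcal C^{\alpha-1}\subset C^\gamma$.

We consider triples $U=(\xi,p,V)$. Here $\xi\in C^{1,\gamma}(\{|y|<R\};\C)$, the function $p\in C^{1,\gamma}(D_R;\R^m)$ is single-valued, and $V$ is $\R^m$-valued with $V\in\mathcal C^\alpha$ and $DV\in\mathcal C^{\alpha-1}$. Let $\|U\|_R$ be the sum of these norms, and let
\[
 |U|_R=\sup|\xi|+\sup|p|+\sup r^{1-\alpha}|V|.
\]

Fix an even mollifier $\phi$ supported in the unit ball of $\R^{n-2}$, and put
\[
 E\xi(x,y)=\int\xi(y+rw)\phi(w)\,dw.
\]
The operator $E$ is bounded on $C^{1,\gamma}$, reproduces affine functions and commutes with translations in $y$. Off the axis, $E\xi$ is smooth. The model operator is
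\[
 L(\xi,V)=\Delta(V-D\varphi\cdot E\xi).
\]
We consider the system
\begin{equation}\label{model}
 \Delta p=\dv f_1+\psi_1\ \text{ in }D_R,\qquad L(\xi,V)=\dv f_2+\psi_2\ \text{ off the axis}.
\end{equation}
We write $\|f,\psi\|_R$ for the sum of the $C^\gamma$ norms of $f_1,\psi_1$ and the $\mathcal C^{\alpha-1}$ norms of $f_2,\psi_2$.

Note that $L(\xi,0)=0$ when $\xi$ is affine. So blowing up \eqref{model} at a point $Y$ of the axis gives
\begin{equation}\label{boundary}
 \Delta V_Y=\dv(f_2)_Y.
\end{equation}

\begin{lemma}\label{schauder}
For every $\varepsilon>0$ there is $C=C(\varepsilon,n,m,q,\alpha,\gamma)$ such that solutions of \eqref{model} satisfy
\[
 \|U\|_{1/2}\le\varepsilon\|U\|_1+C\big(\|f,\psi\|_1+|U|_1\big).
\]
\end{lemma}

\begin{proof}
For $p$ this is the usual Schauder estimate. Suppose that it fails for $(\xi,V)$. Then there is a sequence with $\|U_j\|_1=1$ and $\|(\xi_j,0,V_j)\|_{1/2}\ge\varepsilon/2$, for which the data and $|U_j|_1$ tend to zero. We may assume that $\varphi_j\to\varphi$.

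Then $\xi_j\to0$ in $C^1_{\rm loc}$, and $V_j\to0$ in $C^{1,\gamma}_{\rm loc}$ off the axis. Comparing $(V_j)_Y$ with $V_j$ at a small fixed distance from the axis shows that $(V_j)_Y\to0$ uniformly on $\mathcal W$. By \eqref{boundary}, this convergence holds in $C^{1,\gamma}(\mathcal W)$. So a fixed part of the norm is carried by one of the seminorms $[V_j]$, $[DV_j]$, $[D\xi_j]_\gamma$, at a point $Y_j$ of the axis and a scale $\rho_j\to0$.

Let $\ell_j$ be the affine Taylor polynomial of $\xi_j$ at $Y_j$, and put
\[
 \hat V_j=\rho_j^{-\alpha-\gamma}\big(V_j-(V_j)_{Y_j}\big)(Y_j+\rho_j\,\cdot\,),\qquad\hat\xi_j=\rho_j^{-1-\gamma}(\xi_j-\ell_j)(Y_j+\rho_j\,\cdot\,).
\]
By \eqref{boundary}, these solve the second equation in \eqref{model} with data tending to zero. A subsequence converges, $\hat\xi_j$ in $C^1_{\rm loc}$ and, by interior estimates, $\hat V_j$ in $C^{1,\gamma}_{\rm loc}$ off the axis. Hence the limit $(\hat\xi,\hat V)$ is not zero. It satisfies
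\[
 |\hat V|\le Cr^\alpha|X|^\gamma,\qquad|\hat\xi|\le C|y|^{1+\gamma},\qquad\hat\xi\in C^{1,\gamma}_{\rm loc}.
\]

The function $W=\hat V-D\varphi\cdot E\hat\xi$ is harmonic. It satisfies $|W|\le C|X|^{\alpha+\gamma}$, and $W=-D\varphi\cdot\hat\xi(y)+O(r^\alpha)$ near the axis. Apply Lemma~\ref{modes} on $B_R$ and let $R\to\infty$. Since $\gamma<1/q$, we find that $W$ is a sum of homogeneous terms of degree at most $\alpha$. The bound at the origin forces $W=0$. Then $\hat\xi=0$ and $\hat V=0$, a contradiction.
\end{proof}

\noindent{\bf Normal pieces.} Consider coordinates $(X,t)\in(-3,3)^{n+m}$ on $\mathcal M$, with the metric multiplied by a constant. Write $\langle\,\cdot\,\rangle$ for the average over the $q$ sheets. A \emph{$\delta$-normal piece} consists of a triple $U=(\xi,p,V)$ on $D_1$ with $\langle V\rangle=0$ and a number $a\in(0,\delta]$, such that
\[
 \|g-g_{\rm Eucl}\|_{C^3([-2,2]^{n+m})}+\|U-(0,0,\varphi)\|_1\le\delta
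\]
for some $\varphi$ as above, and such that
\[
 F=(\Phi,\ p+aV),\qquad\Phi(x,y)=(x+E\xi(x,y),\,y),
\]
is a minimal immersion off the axis.

\begin{lemma}\label{normal}
There is a countable family of charts with scale factors, independent of $g$, with the following property. In the situation of Theorem~\ref{piece}, for every $\delta>0$ and arbitrarily near any point over $\B$, a part of the graph is a $\delta$-normal piece in one of these charts, with the same $q$, $\alpha$ and $\gamma$.
\end{lemma}

\begin{proof}
Compose the charts of a countable atlas with rational affine maps, and allow rational scale factors. Let $\delta'\ll\delta$. Choose a chart in which, at the given point, $g$ is within $\delta'$ of the Euclidean metric and the tangent plane is within $\delta'$ of the horizontal one. By Lemma~\ref{chart}, we may apply Theorem~\ref{piece} again in this chart. We obtain \eqref{asymp}, with the same $\alpha$, around a nearby branch point $Z$.

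Translate the point over $Z$ to the origin, rotate the $X$ variables so that $T_Z\B$ is the axis, and dilate by $\rho^{-1}$. We may do all of this with rational approximations, and it preserves the fibers. Then $\B$ is the graph of a function $\xi$. Put
\[
 p=\bar u\circ\Phi,\qquad a=|c_Z|\rho^{\alpha-1},\qquad V=a^{-1}v\circ\Phi.
\]
By \eqref{asymp}, $V$ has the required form, and $V_Y$ is the rescaled $\varphi_{\Phi(Y)}$ composed with $D\Phi(Y)$. The norm of $U-(0,0,\varphi)$ is at most $C_0\delta'+C\rho^\gamma$. Now take $\rho$ small.
\end{proof}

\noindent{\bf The differentiated system.} We shall need metrics of the form $g+h$, where $h=\sum h_{ab}(X)\,dt^adt^b$ is smooth and independent of $t$. Put $H=h\circ\Phi$. Suppose that we have a $\delta$-normal piece for $g+h$, and that $\|h\|_{C^3}\le\delta$.

Vary the area of $F$ in the $t$-directions, keeping $\Phi$ fixed. This gives an equation
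\[
 \dv\mathsf A=\mathsf B,
\]
where $\mathsf A$ and $\mathsf B$ are smooth functions of $(F,DF,H)$ determined by $g$. No derivative of $h$ occurs. If $g$ is Euclidean and $w=p+aV$, then
\begin{equation}\label{flat}
 \mathsf A=(I+H)\,Dw\,J(D\Phi)+O(|Dw|^3),\qquad\mathsf B=0,
\end{equation}
where $J(T)=(\det T)\,T^{-1}(T^{-1})^{\mathsf T}$.

Split the equation into its average and the remainder:
\begin{equation}\label{split}
 \dv\langle\mathsf A\rangle=\langle\mathsf B\rangle,\qquad\dv\frac{\mathsf A-\langle\mathsf A\rangle}a=\frac{\mathsf B-\langle\mathsf B\rangle}a.
\end{equation}
The first equation holds weakly across the axis. By the fundamental theorem of calculus, both quotients in the second are linear in the values of $(V,DV)$ on the $q$ sheets. Their coefficients are smooth functions, uniformly in $a$, of $\Phi,D\Phi,p,Dp,H$ and the values of $(aV,aDV)$ on the sheets. So these coefficients belong to $C^\gamma$.

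Since $\varphi\circ\Phi$ solves $\dv\big(D(\varphi\circ\Phi)J(D\Phi)\big)=0$ for every $\Phi$, the linearization of $\dv\big(DV\,J(D\Phi)\big)$ at $(\xi,V)=(0,\varphi)$ is $L$.

Let $\partial^k$ be a derivative of order $k\ge1$ in $y$, and let $U^{(k)}=\partial^kU$. Differentiate \eqref{split}. By \eqref{flat}, the coefficients of the top order terms differ from their values at $(0,0,\varphi)$, for the Euclidean metric and $a=0$, by at most $C_0\delta$ in the relevant norms. We obtain
\begin{equation}\label{diff}
 \Delta p^{(k)}=\dv f_1+\psi_1,\qquad L(\xi^{(k)},V^{(k)})=\dv\big(f_2-(\partial^kH)D\varphi\big)+\psi_2,
\end{equation}
with
\begin{equation}\label{errors}
 \|f,\psi\|_R\le C_0\delta\big(\|U^{(k)}\|_R+\|\partial^kH\|_{C^\gamma(D_R)}\big)+C_k.
\end{equation}
Here $C_k$ depends on $\|g\|_{C^{k+3}}$ and on the norms of the $y$-derivatives of $U$ and $H$ of order less than $k$.

To check the dependence of $C_k$, consider a term that contains neither $\partial^kH$ nor a first derivative of $E\xi^{(k)}$, $p^{(k)}$ or $V^{(k)}$. It is a product of factors controlled at the previous order. In particular, $E\xi^{(k)}$ and $p^{(k)}$ are controlled in $C^\gamma$, and $V^{(k)}$ is controlled in $\mathcal C^{\alpha-1}$. In the second equation, every such term retains a factor in $\mathcal C^{\alpha-1}$.

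\begin{proposition}\label{tangential}
There is $\delta_1=\delta_1(n,m,q,\alpha,\gamma)>0$ such that, if $\delta\le\delta_1$, all $y$-derivatives of $U$ exist and have finite norm on $D_R$ for every $R<1$. For derivatives of order $j<k$, the norms $\|U^{(j)}\|_{3/4}$ are bounded by a constant $C_k$ that depends, besides $n,m,q,\alpha,\gamma$, only on $k$, $\|g\|_{C^{k+3}}$ and $\|h\|_{C^{k-1,\gamma}}$. Moreover,
\begin{equation}\label{top}
 \|U^{(k)}\|_{1/2}\le C_0\|\partial^kH\|_{C^\gamma(D_{3/4})}+C_k.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $k$. At first, replace the last derivative by a difference quotient. The resulting triple has finite norm, and it satisfies \eqref{diff} and \eqref{errors}. Its weak norm $|\cdot|$ is bounded at the previous order. The $C^\gamma$ norm of $\partial^kH$ is bounded in terms of $\|h\|_{C^{k,\gamma}}$ and the previous order, because $\partial^k\Phi$ is bounded in $C^\gamma$ at that order.

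Apply Lemma~\ref{schauder} on all translates and dilates of $D_1$ centered on the axis, and apply the interior Schauder estimates away from the axis. First choose $\varepsilon$, and then $\delta_1$, so that the terms $\varepsilon\|U^{(k)}\|$ and $C_0\delta\|U^{(k)}\|$ can be absorbed as in \cite[Section 2.8]{Sim96}. These choices are independent of $k$. We obtain bounds on smaller domains, uniformly in the increment, and we pass to the limit. For the domains $D_{1/2}\subset D_{3/4}$, the constant multiplying $\|\partial^kH\|_{C^\gamma}$ is independent of $k$.
\end{proof}

\section{An obstruction for the linearized problem}

Assume that $(\alpha,m)\ne(3/2,1)$. We choose finitely many real symmetric $m\times m$ matrices $S$, and compact sets $\mathcal K_S$ covering the unit sphere of $\C^m$, as follows.

If $\alpha\ne3/2$, take only $S=I$. If $\alpha=3/2$, then $m\ge2$, so no $c\ne0$ is an eigenvector of every real symmetric matrix. By compactness we can arrange that $Sc\notin\C c$ for all $c\in\mathcal K_S$.

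\begin{lemma}\label{obstruction}
There are a vector $\kappa=(s,0,1,0,\dots,0)\in\R^2\times\R^{n-2}$, with $0<s<1$, and a number $\delta_0>0$, both depending only on $n,m,q,\alpha,\gamma$, such that the following holds. Let $c\in\mathcal K_S$, $|\kappa'-\kappa|\le\delta_0$ and $\theta_0\in\R$. Then the equation
\begin{equation}\label{wave}
 L(\xi,V)=\dv\big(\cos(\theta_0+\kappa'\cdot X)\,S\,D\varphi+e\big)
\end{equation}
has no solution on the $q$-fold cover of $\R^n\setminus\{r=0\}$ such that $\xi\in C^1$ and $D\xi$ have polynomial growth and
\[
 |V|+r|DV|\le Cr^\alpha|X|^\gamma\ \text{ for some }C,\qquad|e|\le\delta_0r^{\alpha-1}|X|^\gamma.
\]
\end{lemma}

\begin{proof}
We choose $l\in q^{-1}\Z$, with $0<l<\alpha$, and a unit vector $\nu\in\C^m$. Dot products of complex vectors are bilinear.
\begin{itemize}
\item If $\alpha>2$, take $l=\alpha-2$ and $\nu=\bar c$.
\item If $\alpha<2$ and $\alpha\ne3/2$, take $l=2-\alpha$ and $\nu=c$.
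\item If $\alpha=3/2$, take $l=1/2$, and take $\nu$ with $\nu\cdot c=0$ and $|\nu\cdot Sc|\ge C_0^{-1}$.
\end{itemize}
Let $\zeta\in C_c^\infty(\R^{n-2})$ equal $1$ near $(1,0,\dots,0)$ and be supported in $\{\eta_1>1/2\}$. With $K_l$ the modified Bessel function, put
\[
 \Gamma(r,\theta,y)=\nu\,e^{-il\theta}\int\zeta(\eta)K_l(|\eta|r)e^{-i\eta\cdot y}\,d\eta.
\]
This function is harmonic. It decays rapidly as $|X|\to\infty$, and $|\Gamma|+r|D\Gamma|=O(r^{-l})$ near the axis.

Test \eqref{wave} with $\Gamma$, cut off at distance $\varepsilon$ from the axis. The cutoff terms involving $V$ or the right hand side are $O(\varepsilon^{\alpha-l})$. The function $D\varphi\cdot E\xi$ contains only the angular modes $ce^{i(\alpha-1)\theta}$ and $\bar ce^{-i(\alpha-1)\theta}$. Its pairing with $\Gamma$ vanishes after integration in $\theta$, because either $l\ne\alpha-1$ or $\nu\cdot c=0$. Letting $\varepsilon\to0$ and using $\Delta\varphi=0$, we get
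\begin{equation}\label{pairing}
 \Big|\int\sin(\theta_0+\kappa'\cdot X)\,S(D\varphi\cdot\kappa')\cdot\Gamma\Big|=\Big|\int e\cdot D\Gamma\Big|\le C_0\delta_0.
\end{equation}

Integration in $y$ selects one of the two exponentials in the sine. So the left hand side is independent of $\theta_0$, and it is continuous in $\kappa'$, uniformly in $c$ and $\nu$. For $\kappa'=\kappa$ it is a fixed positive multiple of $s\,|\mathcal I(s)|$, where
\[
 \mathcal I(s)=\int_0^\infty\!\!\int_0^{2\pi q}e^{isr\cos\theta}\Big[(\nu\cdot Sc)\,e^{i(\alpha-1-l)\theta}+(\nu\cdot S\bar c)\,e^{-i(\alpha-1+l)\theta}\Big]r^\alpha K_l(r)\,d\theta\,dr.
\]
Recall that $K_l$ is positive and decays exponentially. A term $e^{ij\theta}$ in the bracket contributes nothing if $j\notin\Z$. If $j\in\Z$, it contributes a nonzero multiple of $s^{|j|}$, plus terms of higher order in $s$.

If $\alpha>2$, the two values of $j$ are $1$ and $3-2\alpha<-1$, and the first term has coefficient $|c|^2=1$. If $\alpha<2$ and $\alpha\ne3/2$, they are $2\alpha-3\notin\Z$ and $-1$, and the second term has coefficient $1$. If $\alpha=3/2$, they are $0$ and $-1$, and the first term has coefficient $\nu\cdot Sc$.

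In every case, for a fixed small $s>0$, $|\mathcal I(s)|$ is bounded below uniformly in $c\in\mathcal K_S$. This contradicts \eqref{pairing} if $\delta_0$ is small.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem A]
The regular points form a relatively open set by definition. Given a ball meeting $\B_u$, apply Lemma~\ref{reduce}. Then apply Theorem~\ref{piece} to each irreducible summand in turn, shrinking the ball each time. This gives all the required properties except the smoothness of $\B_u$.

By Lemma~\ref{normal}, one summand contains a $\delta_1$-normal piece. By Proposition~\ref{tangential} with $h=0$, the map $y\mapsto(\xi(y),y,p(0,y))$ is smooth. It parametrizes the part of that summand lying over $\B_u$. Its projection in the original coordinates is a smooth parametrization of a piece of $\B_u$.
\end{proof}

\begin{proof}[Proof of Theorems B and C]
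Fix a chart from Lemma~\ref{normal}. Fix $q$, $\alpha$ and a rational $\gamma$ as in Section~5, with $(\alpha,m)\ne(3/2,1)$, and fix one of the matrices $S$ of Section~6. Let $\delta>0$ be small, depending only on $n,m,q,\alpha,\gamma$. Let $\mathcal G$ be the set of smooth metrics that have a $\delta$-normal piece with these data and with $c\in\mathcal K_S$.

There are countably many such sets $\mathcal G$. By Lemma~\ref{reduce}, Theorem~\ref{piece} and Lemma~\ref{normal}, a metric lies in one of them if $m\ge2$ and it has a branched minimal graph with nonempty branch set. The same is true if $m=1$ and it has a regular branch point of order other than $3/2$. It therefore suffices to show that $\mathcal G$ is nowhere dense.

\emph{Step 1: the perturbation.} Suppose that the closure of $\mathcal G$ contains a neighborhood of a metric $g$. For some $K$, it then contains all perturbations of $g$ that are supported in a fixed compact part of the chart and are small in $C^K$. Let $k=K+5$, let $\kappa$ be as in Lemma~\ref{obstruction}, and put
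\[
 h_\Lambda=\Lambda^{-k}\chi\,\cos(\Lambda\kappa\cdot X)\sum S_{ab}\,dt^adt^b,
\]
where the cutoff $\chi$ equals $1$ on $[-2,2]^{n+m}$. Then $h_\Lambda\to0$ in $C^{k-1,\gamma}$ as $\Lambda\to\infty$. So there are metrics $g_\Lambda$, converging to $g$ in $C^\infty$, such that $g_\Lambda+h_\Lambda\in\mathcal G$ for all large $\Lambda$. Let $U=U_\Lambda$ be the corresponding triples. We apply Section~5 to $g_\Lambda$ and $h_\Lambda$, with $\partial=\partial/\partial y_1$. Below, $C$ denotes constants that may depend on $k$ but not on $\Lambda$.

The function $\kappa\cdot\partial\Phi$ lies in $[1/2,2]$, and it is bounded in $C^\gamma$. Choose $\rho=\rho(k)$ so small that $(\kappa\cdot\partial\Phi)^k$ varies by at most a factor $2$ on $D_\rho$. Translate $F(0)$ to the origin and dilate by $\rho^{-1}$. This preserves the hypotheses of Section~5, with $\delta$ replaced by $C_0\delta$. Rename $\rho\Lambda$ as $\Lambda$. Now
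\[
 H=\rho^k\Lambda^{-k}\cos(\theta_\Lambda+\Lambda\kappa\cdot\Phi)\,S
\]
for some phase $\theta_\Lambda$.

\emph{Step 2: estimates.} By Proposition~\ref{tangential}, the $y$-derivatives of $U$ of order less than $k$ are bounded independently of $\Lambda$. By the chain rule,
\begin{equation}\label{main}
 \partial^kH=\rho^k(\kappa\cdot\partial\Phi)^k\cos(\theta'_\Lambda+\Lambda\kappa\cdot\Phi)\,S+O(1)\qquad\text{in }C^\gamma(D_{3/4}).
\end{equation}
Put $b=\rho^k(\kappa\cdot\partial\Phi(0))^k$, so that $C^{-1}\le b\le C$. By the choice of $\rho$,
\[
 \|\partial^kH\|_{C^\gamma(D_{3/4})}\le C_0b\Lambda^\gamma+C.
\]
Hence \eqref{top} and \eqref{errors} give
\begin{equation}\label{sizes}
 \|U^{(k)}\|_{1/2}\le C_0b\Lambda^\gamma+C,\qquad\|f,\psi\|_{1/2}\le C_0\delta\,b\Lambda^\gamma+C.
\end{equation}

\emph{Step 3: blow-up at the wavelength.} Let $\ell$ be the affine Taylor polynomial of $\xi^{(k)}$ at $0$. Put
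\begin{gather*}
 \hat\xi=b^{-1}\Lambda\,(\xi^{(k)}-\ell)(\cdot/\Lambda),\qquad\hat V=b^{-1}\Lambda^\alpha\big(V^{(k)}-(V^{(k)})_0\big)(\cdot/\Lambda),\\
 \hat e=b^{-1}\Lambda^{\alpha-1}\big(f_2-(f_2)_0\big)(\cdot/\Lambda).
\end{gather*}
By \eqref{sizes} and \eqref{pointwise}, these converge along a subsequence, locally uniformly off the axis, to limits $\xi_\infty$, $V_\infty$ and $e$. The convergence of $\hat\xi$ and $\hat V$ is in $C^1_{\rm loc}$. The limits satisfy
\begin{gather*}
 |\xi_\infty|+|y||D\xi_\infty|\le C_0|y|^{1+\gamma},\qquad|V_\infty|+r|DV_\infty|\le C_0r^\alpha|X|^\gamma,\\
 |e|\le C_0\delta\,r^{\alpha-1}|X|^\gamma.
\end{gather*}
We may also assume that $c$ converges in $\mathcal K_S$, that the phases converge modulo $2\pi$, and that $D\Phi(0)^{\mathsf T}\kappa\to\kappa'$. Then $|\kappa'-\kappa|\le C_0\delta$.

Subtract from the second equation in \eqref{diff} its blow-up \eqref{boundary} at the origin, and rescale. The term $\psi_2$ becomes $O(\Lambda^{\gamma-1})$. The remainder in \eqref{main} contributes $O(\Lambda^{-\gamma})$. The leading term in \eqref{main} converges to a plane wave, and a constant multiple of $S\,D\varphi$ is divergence free. In the limit we obtain, for some $\theta_0$,
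\[
 L(\xi_\infty,V_\infty)=\dv\big(\cos(\theta_0+\kappa'\cdot X)\,S\,D\varphi+e\big).
\]
The constants $C_0$ do not depend on $k$. So if $\delta$ was chosen with $C_0\delta\le\min\{\delta_0,\delta_1\}$, this contradicts Lemma~\ref{obstruction}. Hence $\mathcal G$ is nowhere dense.
\end{proof}

\end{document}
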